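\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{\bf\normalsize The Closure of the Set of Elasticity Functionals\\
for Finite Deformations and for Plane Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sect}[1]{\refstepcounter{section}%
\begin{center}\textbf{\S\thesection. #1}\end{center}}

\begin{document}
\maketitle\small

\noindent\textbf{Abstract.} We consider an elastic body whose stored energy is
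that of one fixed material multiplied by a positive function of position. We
determine all effective energies that can arise when the contrast is not
bounded. For finite deformations, in every dimension $d\ge2$, the
$\Gamma$-limits are exactly the non-negative lower semicontinuous functionals
that are frame-indifferent and vanish at the identity. For plane linear
elasticity, the Mosco limits are exactly the non-negative lower semicontinuous
quadratic functionals that vanish on rigid displacements. Such a description was
known for three-dimensional linear elasticity. The proofs use composites of
stiff grains separated by thin soft layers. The layers are controlled by
extension from the stiff phase and by the Friedrichs--Poincar\'e inequality, as
in the homogenization of elastic porous media.

\normalsize

\begin{center}\textbf{Introduction}\end{center}

The subject of this article is the range of macroscopic behaviour that an
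elastic composite can have. Let a body occupy the cube $\Omega=(0,1)^d$, and let
its energy be
\[
E_a(u)=\int_\Omega a(x)\,W(\nabla u)\,dx .
\]
The density $W$ describes a fixed material. The positive coefficient $a$
describes the microstructure and is at our disposal. We speak of
\textbf{model N} when $u$ is a finite deformation and $W$ is frame-indifferent.
We speak of \textbf{model L} when $d=2$, $u$ is a small displacement and $W$ is a
quadratic form of the strain. The \textit{closure problem} asks for all
functionals that are variational limits of sequences $E_{a_n}$.

If the coefficients stay between two positive constants and $W$ has standard
growth, every limit is again an integral of a function of $x$ and $\nabla u$
\cite{DM}. Without such bounds this fails, and non-local terms \cite{BB} and
second-gradient terms \cite{PS} may appear. For scalar diffusion, U.~Mosco
\cite{MO} showed that the limits are Dirichlet forms. M.~Camar-Eddine and
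P.~Seppecher \cite{CS1} proved that, in three dimensions, all Dirichlet forms
vanishing on constants occur. In elasticity, G.~Milton and A.~Cherkaev \cite{MC}
showed how to realize any positive definite elasticity tensor. Camar-Eddine and
Seppecher \cite{CS2} then solved the closure problem for
\textit{three-dimensional linear} elasticity: every non-negative lower
semicontinuous quadratic functional that vanishes on rigid displacements is a
limit. Their theorem is the closest predecessor of ours.

Two cases lie outside that theorem, and we know of no earlier solution of either.
The first is finite elasticity. Here Milton \cite{MI} characterized the affine
macroscopic motions of periodic bar-and-pivot structures with one degree of
freedom, and $\Gamma$-limits have been computed for particular mechanisms (see,
for example, \cite{DEK}). The second is plane elasticity, where distant points
cannot be joined by fibres that pass one another. For equicoercive scalar
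problems in the plane, non-local effects are in fact impossible \cite{BC}. For
plane elasticity, M.~Briane and M.~Camar-Eddine \cite{BCE} proved compactness
under an $L^1$ bound on the coefficients, and gave a second-gradient limit
without it. F.~Guevara Vasquez, G.~Milton and D.~Onofrei \cite{GMO}
characterized the responses of finite planar spring networks.

In the present work both cases are solved. We show that the closure consists
\begin{itemize}
\item[\textbf{(I)}] in model \textbf{N}, of all lower semicontinuous
frame-indifferent functionals with values in $[0,\infty]$ that vanish at the
identity (Theorem \ref{thN});
\item[\textbf{(II)}] in model \textbf{L}, of all non-negative lower
semicontinuous quadratic functionals that vanish on rigid displacements
(Theorem \ref{thL}).
\end{itemize}

The analytic idea is taken from A.~Meirmanov's study of elastic porous media
\cite{ME}. There all physical parameters tend to their limits together with the
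pore size $\varepsilon$. The displacement is extended from the skeleton, and the
difference is estimated in the pores by the Friedrichs--Poincar\'e inequality;
these two tools go back to \cite{ACDP} and \cite{TA}. One regime found in
\cite{ME} is that of a viscosity $\alpha_\mu$ with $\alpha_\mu\to0$ and
$\alpha_\mu/\varepsilon^2\to\infty$. In it the viscous stress disappears from the
limit, and yet the filler is forced to follow the skeleton. We use the same
regime as a means of construction. We cut the body into stiff grains by soft
layers of width $\delta$ and modulus $\alpha$, where
\[
\alpha\,\delta^{1-p}\to0,\qquad \alpha\,\delta^{-p}\to\infty
\]
and $p$ is the growth exponent of $W$. The first relation lets the grains move
apart at no cost, and the second keeps the layers under control. Small stiff
bridges across the layers act as pivots. In the limit the composite becomes a
mechanism (Theorem \ref{thG}).

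It then remains to design the mechanisms. That linkages are universal is an old
idea \cite{KE,KM}, and there is a version without crossings \cite{AD}. We do not
use those theorems, because our pivots must be distinct points of $\Omega$ while
the motions may be arbitrarily large. Instead we observe that in model
\textbf{N} finitely many prescribed states suffice, and we produce them by a
direct planar construction.

\sect{Models N and L}

\textbf{1.1. Energies and convergence.} A \textit{coefficient} is a function
$a:\Omega\to(0,\infty)$ that is measurable and takes finitely many values. The
functional $E_a$ is defined on $L^p=L^p(\Omega;\RR^d)$ and equals $+\infty$
outside $W^{1,p}$.

In model \textbf{N} we have $d\ge2$ and $1<p<\infty$, and $\G$ is the group of
rigid motions $g(x)=Rx+b$, $R\in SO(d)$. We make the following assumption.

\begin{assumption}\label{as}
The function $W:\RR^{d\times d}\to[0,\infty]$ is Borel, and for some $c_0>0$
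\begin{equation}\label{W1}
W(I)=0,\qquad W(RF)=W(F),\qquad W(F)\ge c_0\dist^p(F,SO(d))
\end{equation}
for all $F$ and all $R\in SO(d)$. There is a constant $C_0$ such that, for every
cube $Q$ and every $v\in W^{1,p}(Q;\RR^d)$, some $\tilde v\in v+W^{1,p}_0(Q;\RR^d)$
satisfies
\begin{equation}\label{W2}
\int_Q W(\nabla\tilde v)\,dx\le C_0\int_Q(1+|\nabla v|^p)\,dx .
\end{equation}
\end{assumption}

By \eqref{W1} there is a constant $C_1$ with
\begin{equation}\label{W3}
|F|^p\le C_1(1+W(F)).
\end{equation}

\begin{remark}
If $W(F)\le C_0(1+|F|^p)$, then \eqref{W2} holds with $\tilde v=v$. For $p<d$ it
is enough to have such a bound on the set $\det F=1$. Indeed, the convex
integration of \cite{KRW} gives $\tilde v\in v+W_0^{1,p}$ with
$\det\nabla\tilde v=1$ a.e.\ and
$\int|\nabla\tilde v-\nabla v|^p\le C\int|\det\nabla v-1|^{p/d}$. Thus the
three-dimensional neo-Hookean densities $|F|^2-3-2\log\det F$ on $\{\det F>0\}$
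and $|F|^2-3$ on $\{\det F=1\}$, extended by $+\infty$, satisfy Assumption
\ref{as}. The result of \cite{KRW} is used for these examples only.
\end{remark}

In model \textbf{L} we have $d=p=2$. The density $W(F)$ is a positive definite
quadratic form of $F+F^T$, and $\G$ is the space of rigid displacements
$g(x)=Ax+b$, $A^T=-A$. Here \eqref{W2} holds with $\tilde v=v$. In both models
$W(\nabla g)=0$ for $g\in\G$.

A sequence $\Phi_n$ \textit{$\Gamma$-converges} to $\Phi$ if two conditions hold:
$\liminf\Phi_n(u_n)\ge\Phi(u)$ whenever $u_n\to u$ in $L^p$; and for every $u$
there are $u_n\to u$ with $\limsup\Phi_n(u_n)\le\Phi(u)$. The convergence is
\textit{in the sense of Mosco} if the first condition holds also for weakly
convergent sequences.

\medskip
\textbf{1.2. Mechanisms.}

\begin{definition}
A \textit{mechanism} is a finite multigraph without loops. Its vertices are
called \textit{bodies}, and each edge is either a \textit{pin} or a
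\textit{spring}. Each pin carries a point $z\in\Omega\cap\QQ^d$, and different
pins carry different points. Each spring has a \textit{lower} and an
\textit{upper} body. The graph must remain connected when the springs are
deleted. The mechanism is \textit{planar} if the whole graph is planar.

A \textit{configuration} is a family $g_B\in\G$, indexed by the bodies, such that
$g_B(z)=g_{B'}(z)$ for every pin $z$ joining $B$ and $B'$.
\end{definition}

\textbf{1.3. Geometry of the composite.} Divide $\Omega$ into open cubes of side
$h$, called \textit{cells}. The direction $e_d$ is called vertical. A
\textit{layout} of a mechanism assigns one cell $Q_j$ to the $j$-th spring and
each of the other cells to a body, subject to three conditions.

(i) The cells of each body form a non-empty family connected through faces.

(ii) Each pin $z$ is a vertex of the grid. The cells touching $z$ belong to the
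two bodies joined by the pin, and both bodies occur.

(iii) The cells touching $Q_j$ belong to the two bodies joined by the spring. The
cell just below $Q_j$ belongs to the lower body, and the cell just above it
belongs to the upper body.

Let $\Sigma$ be the union of the closed faces that separate cells of different
bodies and of the lateral faces of the cells $Q_j$. The other interior faces are
called \textit{bonded}. For small $\delta>0$ define the \textit{layer} and the
\textit{bridges} by
\[
\Sigma^\delta=\{x\in\Omega:\dist_\infty(x,\Sigma)<\delta\},\qquad
P_z=\{x:|x-z|_\infty<2\delta\},
\]
where $z$ runs over the pins. Fix numbers $\kappa_j>0$ and put
\begin{equation}\label{coef}
\alpha=\delta^{p-1/2},\qquad\beta=\delta^{1/2-d},\qquad
a^\delta=\begin{cases}
\alpha&\text{in }\Sigma^\delta\setminus\bigcup_zP_z,\\
\kappa_j&\text{in }Q_j\setminus\Sigma^\delta,\\
\beta&\text{elsewhere.}\end{cases}
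\end{equation}

A map $v\in L^p$ is \textit{admissible} if there is a configuration with the
following properties: $v=g_B$ in the cells of each body $B$; $v\in W^{1,p}(Q_j)$
for each $j$; and the traces of $v$ on the lower and upper faces of $Q_j$ are the
motions of the lower and upper bodies of the spring. For a cell $Q$ we write
\[
m_Q(v)=\inf\Bigl\{\int_QW(\nabla w)\,dx:\ w\in v+W^{1,p}_0(Q;\RR^d)\Bigr\}.
\]

\sect{Formulation of the main results}

The first theorem describes the limiting regime of the composite \eqref{coef}.

\begin{theorem}\label{thG}
Fix a mechanism, a layout and the numbers $\kappa_j$. Let $\delta\searrow0$.

\textbf{(I)} In both models, for every admissible $v$ there are $v^\delta\to v$
in $L^p$ with
\[
\limsup E_{a^\delta}(v^\delta)\le\sum_j\kappa_j\int_{Q_j}W(\nabla v)\,dx .
\]

\textbf{(II)} In model \textbf{N}, let $E_{a^\delta}(v^\delta)\le\Lambda$. Then
there are vectors $b^\delta$ and a subsequence along which $v^\delta-b^\delta$
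converges strongly in $L^p$ to an admissible map $v$, and
\begin{gather}
\liminf E_{a^\delta}(v^\delta)\ge\sum_j\kappa_j\,m_{Q_j}(v),\label{low}\\
\int_{Q_j}|\nabla v|^p\,dx\le C_1(h^d+\Lambda/\kappa_j)\quad\text{for all }j.
\label{spr}
\end{gather}

\textbf{(III)} In model \textbf{L}, let $E_{a^\delta}(v^\delta)\le\Lambda$ and
$v^\delta\to v$ weakly in $L^2$. Then $v$ is admissible and
$\liminf E_{a^\delta}(v^\delta)\ge\sum_j\kappa_j\int_{Q_j}W(\nabla v)\,dx$.
\end{theorem}

The next two theorems solve the closure problem.

\begin{theorem}\label{thN}
In model \textbf{N}, a functional $\Phi:L^p\to[0,\infty]$ is the $\Gamma$-limit
of some sequence $E_{a_n}$ if and only if it is lower semicontinuous and
\begin{equation}\label{obj}
\Phi(\id)=0,\qquad\Phi(g\circ u)=\Phi(u)\quad\text{for all }g\in\G,\ u\in L^p .
\end{equation}
The coefficients can be chosen so that, for every $u$ with $E_{a_n}(u)\le n$,
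there is $u'$ with
\begin{equation}\label{near}
\|u-u'\|_{L^p}\le1/n,\qquad\Phi(u')\le E_{a_n}(u)+1/n .
\end{equation}
For this choice the following assertions hold.

\textbf{(I)} If $\Phi$ is sequentially weakly lower semicontinuous, the
convergence holds in the sense of Mosco.

\textbf{(II)} If the sets $\{\Phi\le\Lambda,\ \int_\Omega u\,dx=0\}$ are
precompact in $L^p$, then so is every sequence $u_n$ with zero means and
$\sup_nE_{a_n}(u_n)<\infty$.
\end{theorem}

We call $\Phi:L^2\to[0,\infty]$ \textit{quadratic} if $\{\Phi<\infty\}$ is a
linear subspace on which $\Phi$ is a quadratic form.

\begin{theorem}\label{thL}
In model \textbf{L}, a functional $\Phi:L^2\to[0,\infty]$ is the Mosco limit of
some sequence $E_{a_n}$ if and only if it is quadratic, lower semicontinuous and
equal to zero on $\G$.
\end{theorem}

\begin{remark}
By Theorem \ref{thN}, one material with a single well generates, for example, the
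energies
\[
\int_\Omega|\nabla^2u|^2dx,\qquad
\int_\Omega\int_\Omega k(x,y)\bigl(|u(x)-u(y)|-|x-y|\bigr)^2dx\,dy,\quad k\ge0 .
\]
It also generates the indicator of any closed $\G$-invariant set of shapes that
contains the identity. By Theorem \ref{thL}, every isotropic plane material does
the same among quadratic energies, whatever its Poisson ratio.
\end{remark}

\begin{remark}
The functionals $E_a$ do not forbid interpenetration of matter, and densities
that are infinite for $\det F\le0$ are not covered when $p\ge d$. Also,
$\Gamma$-convergence concerns energy levels. Theorem \ref{thN} makes no claim
about paths of low energy between different states.
\end{remark}

\sect{Preliminaries}

\textbf{3.1. Rigidity.} In model \textbf{L} the first assertion below is Korn's
inequality. In model \textbf{N} it follows from \eqref{W1} and the rigidity
estimate of G.~Friesecke, R.~James and S.~M\"uller \cite{FJM}; for $p\ne2$ see
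\cite{CoS}.

\begin{lemma}\label{rig}
For every cube $Q$ and every $v\in W^{1,p}(Q;\RR^d)$ there is $g\in\G$ with
\[
\int_Q(v-g)\,dx=0,\qquad\int_Q|\nabla v-\nabla g|^pdx\le C\int_QW(\nabla v)\,dx,
\]
where $C$ does not depend on $Q$. Consequently, if $T\subset Q$ is a cube with
$|T|\ge4^{-d}|Q|$, then
\begin{equation}\label{korn}
\int_Q|\nabla v|^pdx\le C\int_QW(\nabla v)\,dx+C\int_T|\nabla v|^pdx .
\end{equation}
\end{lemma}

Inequality \eqref{korn} holds because the constant matrix $\nabla g$ can be
estimated on $T$.

\medskip
\textbf{3.2. Extension and the Friedrichs--Poincar\'e inequality.} For a cell $Q$
put $Q^\delta=\{x\in Q:\dist(x,\partial Q)>\delta\}$.

\begin{lemma}\label{ext}
Let $0<\delta<h/8$. The following hold with constants independent of $\delta$.

(a) Every $w\in W^{1,p}(Q^\delta)$ has an extension to $Q$ whose $W^{1,p}(Q)$
norm is at most $C\|w\|_{W^{1,p}(Q^\delta)}$.

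(b) If $w\in W^{1,p}(Q)$ vanishes in $Q^\delta$, then
$\|w\|_{L^p(Q)}\le C\delta\|\nabla w\|_{L^p(Q)}$.

(c) If $w\in W^{1,p}(Q)$, then
$\int_{Q\setminus Q^{2\delta}}|w|^pdx\le C\delta\|w\|^p_{W^{1,p}(Q)}$.
\end{lemma}

\begin{proof}
For (a), reflect in the faces of $Q^\delta$. For (b), let $T_s$ be the homothety
about the centre of $Q$ with ratio $1-2s\delta/h$. Then $w\circ T_1=0$, and so
$|w(x)|\le\sqrt d\,\delta\int_0^1|\nabla w(T_sx)|\,ds$. The Jacobians of $T_s$ are
at least $(3/4)^d$, and (b) follows. For (c), apply the embedding
$W^{1,p}(0,h)\subset L^\infty(0,h)$ on the lines normal to each face.
\end{proof}

\textbf{3.3. Filling and gluing.} Property \eqref{W2} holds with $Q$ replaced by
any open set $U\subset\Omega$. To see this in model \textbf{N}, write $U$, up to
a null set, as a disjoint union of dyadic cubes and correct $v$ in each of them.
By \eqref{W2} and \eqref{W3}, the sum of the corrections converges in
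$W^{1,p}_0(U)$. We call this operation \textit{filling} $U$. In model \textbf{L}
filling leaves $v$ unchanged.

\begin{lemma}\label{glue}
Let $v^\delta,v\in W^{1,p}(Q;\RR^d)$, $v^\delta\to v$ in $L^p(Q)$ and
$\|\nabla v^\delta\|_{L^p(Q^\delta)}\le C$. Then
$\liminf\int_{Q^\delta}W(\nabla v^\delta)\,dx\ge m_Q(v)$.
\end{lemma}

\begin{proof}
We use De Giorgi's slicing argument. Fix a small $\sigma>0$ and an integer $k$,
and let $\delta<\sigma$. Divide $Q^\sigma\setminus Q^{2\sigma}$ into $k$
concentric shells of equal width. On one of them
$\int|\nabla v^\delta|^p\le C/k$. Let $\varphi$ equal $1$ on the closed cube $D$
enclosed by this shell and $0$ beyond the shell, with $0\le\varphi\le1$ and
$|\nabla\varphi|\le Ck/\sigma$. Take the map $v+\varphi(v^\delta-v)$ and fill
$Q\setminus D$. This gives
\[
m_Q(v)\le\int_{Q^\delta}W(\nabla v^\delta)
+C\int_{Q\setminus Q^{2\sigma}}(1+|\nabla v|^p)
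+\frac Ck+C\Bigl(\frac k\sigma\Bigr)^p\|v^\delta-v\|^p_{L^p(Q)} .
\]
Let $\delta\to0$, then $k\to\infty$, and then $\sigma\to0$.
\end{proof}

\textbf{3.4. Existence of layouts.} Let $K_1,\dots,K_M$ be the open cubes of a
uniform partition of $\Omega$.

\begin{lemma}\label{lay}
Let $B_1,\dots,B_M$ be distinct bodies of a planar mechanism, and let $\theta>0$.
There are layouts with arbitrarily small $h$ in which, outside a subset of
$\Omega$ of measure at most $\theta$, every point of $K_k$ lies in a cell of
$B_k$, $k=1,\dots,M$.
\end{lemma}

\begin{proof}
Give each spring a new rational point of $\Omega$. Now every edge $e$ has its own
point $z_e$. Choose closed piecewise linear balls $D_{B_k}\subset K_k$ that miss
these points and satisfy $\sum_k|K_k\setminus D_{B_k}|\le\theta$. For example,
take a slightly smaller cube and cut thin notches down to the points $z_e$. Next
choose small closed cubes $D_B$ for the other bodies, and small closed cubes
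$Y_e$ with rational sides centred at $z_e$. All the sets $D_B$ and $Y_e$ are to
be disjoint and contained in $\Omega$.

For each edge $e$ with ends $B$ and $B'$ we draw two polygonal arcs in $\Omega$.
One joins $\partial D_B$ to the centre of the lower face of $Y_e$, and the other
joins $\partial D_{B'}$ to the centre of the upper face. If $e$ is a spring, $B$
is its lower body. The arcs must be disjoint, and must meet the chosen balls and
cubes only at their ends. For $d\ge3$ this is possible by general position. For
$d=2$, subdivide every edge once, draw the resulting planar graph in $\Omega$,
and thicken its vertices to small polygonal discs. By the disc theorem \cite{RS},
a piecewise linear homeomorphism of the square carries these discs onto the
corresponding sets $D_B$ and $Y_e$. Finally, slide the two ends on $\partial Y_e$
to the required points within a thin collar of $Y_e$.

Let $X_B$ be the union of $D_B$ and its arcs. These sets are compact, connected
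and disjoint. Take $h$ such that each $z_e$ is a grid vertex and the upper and
lower halves of each $Y_e$ are unions of cells, at least four cells thick. Give
to $B$ the cells whose closures meet $X_B$, together with the halves of the cubes
$Y_e$ on which its arcs end. For small $h$ these families are disjoint, and each
is connected through faces. Add the remaining cells one at a time, each to a body
with which it shares a face. Finally, for each spring $e$, take a cell in the
upper half of $Y_e$ that has $z_e$ as a vertex, and reassign it to the spring.
Conditions (i)--(iii) hold, and the closed cells of $B_k$ cover $D_{B_k}$.
\end{proof}

\sect{Proof of Theorem \ref{thG}}

In this section the constants do not depend on $\delta$. For small $\delta$ we
have $a^\delta\ge\alpha$ everywhere. No cube $Q^\delta$ meets $\Sigma^\delta$, and
no bridge meets a spring cell. By \eqref{coef},
\begin{equation}\label{scale}
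\alpha\delta^{1-p}=\delta^p/\alpha=\beta\delta^d=\delta^{1-d}/\beta=\delta^{1/2}.
\end{equation}

\textbf{4.1. The upper bound.} Let $v$ be admissible. Choose a smooth map
$\omega$ such that, at every pin $z$, $\omega(z)$ is the common value of the two
motions joined there. Put
\[
w^\delta=\omega+\varphi^\delta(v-\omega),\qquad
\varphi^\delta=\min\{1,\delta^{-1}\dist_\infty(\cdot,\Sigma)\}.
\]
The traces of $w^\delta$ match on all faces, so $w^\delta\in W^{1,p}(\Omega)$.
Also $w^\delta=v$ outside $\Sigma^\delta$, and $w^\delta\to v$ in $L^p$. In the
bridges $|v-\omega|\le C\delta$, so $|\nabla w^\delta|\le C$ there. By Lemma
\ref{ext}(c),
\[
\int_{\Sigma^\delta}|\nabla w^\delta|^p\le
C+C\delta^{-p}\int_{\Sigma^\delta}|v-\omega|^p\le C\delta^{1-p}.
\]
Let $v^\delta$ be obtained from $w^\delta$ by filling separately the open sets
$\Sigma^\delta\cap\bigcup P_z$ and $\Sigma^\delta\setminus\bigcup\overline{P_z}$.
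Then
\[
E_{a^\delta}(v^\delta)\le\sum_j\kappa_j\int_{Q_j}W(\nabla v)
+C\beta\delta^d+C\alpha\delta^{1-p},
\]
and the last two terms tend to zero by \eqref{scale}. The difference
$v^\delta-w^\delta$ vanishes in every $Q^\delta$. In model \textbf{L} it is zero.
In model \textbf{N}, \eqref{W3} gives
$\|\nabla(v^\delta-w^\delta)\|_{L^p}^p\le C\delta^{1-p}$, and Lemma \ref{ext}(b)
then gives $\|v^\delta-w^\delta\|^p_{L^p}\le C\delta$. This proves (I).

\medskip
\textbf{4.2. Extension from the grains.} Let $v^\delta$ be as in (II) or (III).
Apply Lemma \ref{rig} in $Q^\delta$ and denote the resulting motion by
$g_Q^\delta$. Extend $v^\delta-g^\delta_Q$ from $Q^\delta$ to $Q$ by Lemma
\ref{ext}(a), and add $g_Q^\delta$. We obtain a map $u_Q^\delta$ that equals
$v^\delta$ in $Q^\delta$ and satisfies
\begin{equation}\label{grain}
\|u^\delta_Q-g^\delta_Q\|^p_{W^{1,p}(Q)}\le
\begin{cases}C/\beta&\text{if $Q$ belongs to a body,}\\
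C&\text{if $Q$ is a spring cell.}\end{cases}
\end{equation}
The matrices $\nabla g_Q^\delta$ are bounded. In model \textbf{N} they are
rotations. In model \textbf{L} the maps $g^\delta_Q$ themselves are bounded,
because $v^\delta$ is bounded in $L^2$. Hence
$\|\nabla u_Q^\delta\|_{L^p(Q)}\le C$. Inequality \eqref{korn} with $T=Q^\delta$
now gives $\|\nabla v^\delta\|^p_{L^p(Q)}\le C/\alpha$. By Lemma \ref{ext}(b),
\begin{equation}\label{follow}
\|v^\delta-u_Q^\delta\|^p_{L^p(Q)}\le C\delta^p/\alpha=C\delta^{1/2}.
\end{equation}
Thus the soft layer follows the grains.

\medskip
\textbf{4.3. Conditions at pins and on bonded faces.} Let $z$ be a pin and $Q$ a
cell touching it. The set $T=P_z\cap Q^\delta$ is a cube of side $\delta$
contained in $Q\setminus Q^{2\delta}$. By \eqref{grain} and Lemma \ref{ext}(c),
\[
\frac1{|T|}\int_T|v^\delta-g_Q^\delta|^p\le C\delta^{1-d}/\beta=C\delta^{1/2}.
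\]
So the mean of $v^\delta$ over $T$ differs from $g^\delta_Q(z)$ by $o(1)$. Next,
$\int_T|\nabla v^\delta|^p\le C(\delta^d+1/\beta)$ and $a^\delta=\beta$ in $P_z$.
Therefore \eqref{korn} gives $\int_{P_z}|\nabla v^\delta|^p\le C\delta^{d-1/2}$.
By Poincar\'e's inequality in $P_z$, the means of $v^\delta$ over $T$ and over
$P_z$ differ by at most $C\delta^{1-1/(2p)}$. It follows that
\begin{equation}\label{pin}
g_Q^\delta(z)-g_{Q'}^\delta(z)\to0\quad\text{for all cells $Q,Q'$ touching }z .
\end{equation}

Now let $Q$ and $Q'$ share a bonded face. Let $Z$ be an open cube of side less
than $h$, centred at the centre of that face and with edges parallel to the axes.
For small $\delta$ the cube $Z$ misses $\Sigma^\delta$, so $a^\delta$ is bounded
below in $Z$. Applying \eqref{korn} with $T\subset Z\cap Q^\delta$, we get
\begin{equation}\label{bond}
\|\nabla v^\delta\|_{L^p(Z)}\le C .
\end{equation}
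Together with Poincar\'e's inequality and \eqref{grain}, this shows that
$g^\delta_Q-g^\delta_{Q'}$ is bounded.

\medskip
\textbf{4.4. Passage to the limit.} Any two cells are connected by a chain of
bonded faces and pins. Hence, in model \textbf{N}, all the maps $g_Q^\delta$
become bounded after we subtract one vector $b^\delta$ from $v^\delta$. In model
\textbf{L} they are bounded already.

Along a subsequence, $g^\delta_Q\to g_Q$, and $u_Q^\delta$ converges weakly in
$W^{1,p}(Q)$ and strongly in $L^p(Q)$. By \eqref{follow}, $v^\delta$ converges
strongly in $L^p(\Omega)$ to a map $v$. This map lies in $W^{1,p}$ of each cell,
and by \eqref{grain} it equals $g_Q$ in the cells of the bodies. By \eqref{bond},
its traces agree on the bonded faces. Two elements of $\G$ that agree on a face
coincide, so $g_Q$ depends only on the body. By \eqref{pin}, these motions form a
configuration. Thus $v$ is admissible.

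Finally, $E_{a^\delta}(v^\delta)\ge\sum_j\kappa_j\int_{Q_j^\delta}W(\nabla v^\delta)$.
In model \textbf{N}, Lemma \ref{glue} gives \eqref{low}, while \eqref{W3} and the
weak lower semicontinuity of the norm give \eqref{spr}. In model \textbf{L} the
density $W$ is convex, and the lower bound in (III) follows. It holds for the
whole sequence, since we may start from any subsequence. \qed

\sect{Proof of Theorem \ref{thN}}

\textbf{5.1. Links.} This subsection applies to both models. The
\textit{relative motion} of $B$ with respect to $A$ is $g_A^{-1}\circ g_B$ in
model \textbf{N} and $g_B-g_A$ in model \textbf{L}.

A \textit{link} is a mechanism without springs, with two distinguished bodies $A$
and $B$, whose graph remains planar when an edge $AB$ is added. Its
\textit{range} is the set of relative motions of $B$ with respect to $A$ over all
configurations. A set $S\subset\G$ is \textit{attainable} if, for every finite
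subset of $\Omega$, there is a link with range $S$ whose pins avoid that subset.

\begin{lemma}\label{sub}
Let $H$ be a finite planar multigraph without loops. Suppose that some edges are
springs, and that the others are oriented, are labelled with attainable sets, and
connect all the vertices. Then there is a planar mechanism with the same springs,
having the vertices of $H$ among its bodies, with the following property. A
family of motions of the vertices of $H$ extends to a configuration if and only
if the relative motion along each labelled edge belongs to its label.

Intersections and products of two attainable sets are attainable, the product
being the sum in model \textbf{L}.
\end{lemma}

\begin{proof}
Replace the labelled edges by links one after another, each time avoiding the
pins already used. A link can be drawn in a thin neighbourhood of the edge that
it replaces, so planarity is preserved. Different links share only vertices of
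$H$, and the configurations of a link are invariant under a common rigid motion.
This proves the first assertion. Two links in parallel give the intersection of
their ranges, and two links in series give the product.
\end{proof}

A \textit{bar} $(z,z')$ is the link with one intermediate body, which is pinned
to $A$ at $z$ and to $B$ at $z'\ne z$.

\medskip
\textbf{5.2. Mechanisms with finitely many states.} We return to model
\textbf{N}, and identify a vector with the translation by that vector.

\begin{lemma}\label{fin}
Every finite set $S\subset\QQ^d$ that contains $0$ is attainable.
\end{lemma}

\begin{proof}
a) Let $S=\{0,t\}$ with $0<|t|\le1$. Since $SO(d)$ is transitive on spheres, the
range of the bar $(z,z')$ is the set of $g\in\G$ for which
\[
f_g(z,z'):=|z-g(z')|^2-|z-z'|^2=0 .
\]
Consider the affine hyperplane
\[
\Pi=\{(z,z')\in\RR^{2d}:(z'+t/2-z)\cdot t=0\}.
\]
On $\Pi$ we have $z\ne z'$, and $f_g=0$ for $g=0$ and for $g=t$. The hyperplane
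$\Pi$ meets $\Omega\times\Omega$, and its rational points are dense in it.

We choose rational pairs in $\Pi\cap(\Omega\times\Omega)$ one at a time. Suppose
that some polynomial of degree at most two vanishes at all the pairs chosen so
far but not on all of $\Pi$. Then we add a pair at which it does not vanish. We
can do this while keeping $z$ and $z'$ away from the forbidden points and from
the points already used, since these restrictions remove only finitely many
proper affine subspaces of $\Pi$. The polynomials form a finite-dimensional
space, so the process stops.

Connect the chosen bars in parallel. The function $f_g$ is a polynomial of degree
at most two, so $g$ lies in the range if and only if $f_g$ vanishes on $\Pi$.
Suppose it does, and fix $z'\in\RR^d$. Then $g(z')$ and $z'$ are equidistant from
every point $z$ of the hyperplane that bisects the segment $[z',z'+t]$. Hence
$g(z')$ is $z'$ or its mirror image $z'+t$. By continuity, $g(z')-z'$ does not
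depend on $z'$. So the range is exactly $\{0,t\}$. The set
$\{0\}=\{0,e_1\}\cap\{0,-e_1\}$ is attainable as well.

b) Let $S=\{0,t\}$ with $t$ arbitrary, and take an integer $n\ge|t|$. By a) and
Lemma \ref{sub}, the sets $\{kt/n:0\le k\le n\}$ and
$\{kt/(n+1):0\le k\le n+1\}$ are attainable. Their intersection is $\{0,t\}$.

c) Let $S=\{0,t_1,\dots,t_r\}$. Put $\rho=\sum|t_k|$ and choose $\tau\in\QQ^d$
with $|\tau|>2\rho$. The sums of sets
\[
S_1=\sum_{k=1}^r\{0,t_k\},\qquad S_2=\{0,-\tau\}+\sum_{k=1}^r\{0,t_k+\tau\}
\]
are attainable and contain $S$. An element of $S_2$ has the form
$\sum_{k\in J}t_k+(|J|-\epsilon)\tau$, where $J\subset\{1,\dots,r\}$ and
$\epsilon\in\{0,1\}$. If it also lies in $S_1$, then its norm is at most $\rho$,
which forces $|J|=\epsilon$. Hence $S_1\cap S_2=S$.
\end{proof}

\begin{lemma}\label{sel}
Let vectors $t_k^i\in\QQ^d$ be given for $1\le k\le M$ and $0\le i\le r$, with
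$t^0_k=0$. There is a planar mechanism with $r$ springs and with distinguished
bodies $B_0,\dots,B_{M+r}$ that has the following properties. The $j$-th spring
has lower body $B_0$ and upper body $B_{M+j}$. Every configuration with
$g_{B_0}=\id$ is in one of the states $i=0,\dots,r$, and each state occurs. Here
\textit{state} $i$ means that
\[
g_{B_k}=t_k^i\quad(1\le k\le M),\qquad
g_{B_{M+j}}=\begin{cases}e_d,&j=i,\\0,&j\ne i\end{cases}\quad(1\le j\le r).
\]
\end{lemma}

\begin{proof}
Denote the translation required of $B_{M+j}$ in state $i$ by $t^i_{M+j}$. Choose
$\tau\in\QQ^d$ with $|\tau|>2\max|t_k^i|$. Add one more body $B_*$, and take the
following labelled edges, where $1\le k\le M+r$ and $i$ runs over $0,\dots,r$:
\[
B_0B_*:\ \{i\tau\}_i,\qquad B_0B_k:\ \{t_k^i\}_i,\qquad
B_*B_k:\ \{t_k^i-i\tau\}_i .
\]
This graph is a family of triangles with a common side, so it is planar. The
springs double existing edges and preserve planarity. All the labels are
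attainable by Lemma \ref{fin}, and we apply Lemma \ref{sub}.

State $i$ occurs with $g_{B_*}=i\tau$. Conversely, let $g_{B_0}=\id$. Then
$g_{B_*}=i\tau$ for some $i$. For each $k$ there are $l$ and $l'$ with
$g_{B_k}=t_k^l$ and $t_k^l-i\tau=t_k^{l'}-l'\tau$. By the choice of $\tau$ we have
$l'=i$, and hence $g_{B_k}=t_k^i$.
\end{proof}

\textbf{5.3. Composites with prescribed states and energies.}

\begin{lemma}\label{comp}
Let $u_0=\id$ and $u_1,\dots,u_r\in L^p$. Let $\lambda_0=0$ and
$\lambda_1,\dots,\lambda_r\in[0,\infty)$, and let $\eta,\Lambda>0$. There is a
coefficient $a$ with the following two properties.

(a) For each $i$ there is $v$ with $\|v-u_i\|_{L^p}\le\eta$ and
$E_a(v)\le\lambda_i+\eta$.

(b) If $E_a(v)\le\Lambda$, then there are $i$ and $g\in\G$ with
$\|v-g\circ u_i\|_{L^p}\le\eta$ and $E_a(v)\ge\lambda_i-\eta$.
\end{lemma}

\begin{proof}
We may assume that $\lambda_j>0$ for $j\ge1$; otherwise add $\eta/2$ to these
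numbers and halve $\eta$. We may also assume that
$\Lambda\ge\max\lambda_j+\eta$.

Choose a partition $K_1,\dots,K_M$ and rational vectors $t_k^i$, with $t_k^0=0$,
such that the maps $\hat u_i(x)=x+t_k^i$, $x\in K_k$, satisfy
$\|\hat u_i-u_i\|_{L^p}\le\eta/4$. Take the mechanism of Lemma \ref{sel}. Two
motions joined by a pin differ by at most $2\sqrt d$ on $\Omega$. Hence there is
a constant $C_*$, depending only on the mechanism, such that
\begin{equation}\label{bdd}
|g_B(x)-x|\le C_*\quad\text{for all bodies $B$ and all $x\in\Omega$,
whenever } g_{B_0}=\id .
\end{equation}

Take a layout from Lemma \ref{lay}, with $\theta$ and $h$ still to be chosen. Let
$\gamma$ be the infimum of $\int_QW(\nabla w)$ over the maps $w$ that equal $x$ on
the lower face of a cell $Q$ and $x+e_d$ on its upper face. It does not depend on
the cell, and
\begin{equation}\label{gam}
c_0h^{d-p}\le\gamma\le Ch^{d-p}.
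\end{equation}
For the upper bound, apply \eqref{W2} to the affine map with these boundary
values. For the lower bound, use \eqref{W1}, H\"older's inequality and
\[
\int_Q\dist(\nabla w,SO(d))\ge\int_Q(e_d\cdot\partial_dw-1)=h^{d-1}.
\]
Put $\kappa_j=\lambda_j/\gamma$.

Let $v$ be an admissible map with $g_{B_0}=\id$ that is in state $i$ and
satisfies \eqref{spr}. Since $v=x$ on the lower face of $Q_j$, \eqref{spr} and
\eqref{gam} give
\[
\int_{Q_j}|v-x|^p\le h^p\int_{Q_j}|\nabla v-I|^p\le Ch^d(1+\Lambda/\lambda_j).
\]
Moreover, $v=\hat u_i$ outside a set of measure at most $\theta$. With
\eqref{bdd} we obtain $\|v-\hat u_i\|^p_{L^p}\le C(\theta+h^d)$, where $C$ does
not depend on $\theta$ or $h$. We now fix $\theta$ and $h$ so small that all such
maps satisfy
\begin{equation}\label{close}
\|v-u_i\|_{L^p}\le\eta/2 .
\end{equation}
We claim that $a=a^\delta$ has both properties when $\delta$ is small.

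To prove (a), take a configuration in state $i$ with $g_{B_0}=\id$. Put $v=x$ in
$Q_j$ for $j\ne i$. If $i\ge1$, choose $v$ in $Q_i$ with the required traces and
with $\kappa_i\int_{Q_i}W(\nabla v)\le\lambda_i+\eta/2$. By \eqref{W3} this map
satisfies \eqref{spr}, and so it satisfies \eqref{close}. Theorem \ref{thG}(I)
gives (a) for all small $\delta$.

Suppose that (b) fails for some maps $v^\delta$ along a sequence $\delta\to0$. Let
$b^\delta$ and $v$ be given by Theorem \ref{thG}(II), and let $g$ be the motion
of $B_0$ in $v$. The map $g^{-1}\circ v$ is in some state $i$ and satisfies
\eqref{spr}. By \eqref{close}, $\|v-g\circ u_i\|_{L^p}\le\eta/2$. If $i\ge1$,
then \eqref{low} and frame indifference give
\[
\liminf E_{a^\delta}(v^\delta)\ge\kappa_i\,m_{Q_i}(g^{-1}\circ v)
\ge\kappa_i\gamma=\lambda_i .
\]
For $i=0$ the bound $\liminf E_{a^\delta}(v^\delta)\ge\lambda_0$ is trivial. So,
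far enough along the subsequence, $v^\delta$ satisfies the conclusion of (b) with
the motion $g+b^\delta$. This is a contradiction.
\end{proof}

\textbf{5.4. Completion of the proof.} Every $\Gamma$-limit is lower
semicontinuous. Each $E_a$ satisfies \eqref{obj}, and $u\mapsto g\circ u$ is an
isometry of $L^p$. Hence the $\Gamma$-limit satisfies \eqref{obj} too.

Conversely, let $\Phi$ be lower semicontinuous and satisfy \eqref{obj}. The set
$\{(u,\Phi(u)):\Phi(u)<\infty\}$ is a subset of the separable space
$L^p\times\RR$. Choose a dense sequence $(u_i,\lambda_i)$ in it, starting with
$(u_0,\lambda_0)=(\id,0)$. Let $a_n$ be given by Lemma \ref{comp} with $r=n$,
$\eta=1/n$ and $\Lambda=n$.

Since $\Phi(g\circ u_i)=\lambda_i$, property (b) is exactly \eqref{near}. The
lower bound in the definition of $\Gamma$-convergence follows from \eqref{near}
and the lower semicontinuity of $\Phi$. Assertions (I) and (II) follow from
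\eqref{near} in the same way.

By property (a), the upper $\Gamma$-limit of $E_{a_n}$ at $u_i$ is at most
$\lambda_i$. The upper $\Gamma$-limit is lower semicontinuous, and the pairs
$(u_i,\lambda_i)$ are dense in the graph of $\Phi$. Hence it is at most $\Phi$
everywhere. \qed

\sect{Proof of Theorem \ref{thL}}

\textbf{6.1. Sliders.} For $\nu\in\QQ^2\setminus\{0\}$, let $S_\nu$ be the set of
constant displacements $t$ with $\nu\cdot t=0$. This set is attainable. Indeed,
in model \textbf{L} the range of the bar $(z,z')$ is
$\{g\in\G:g(z')\cdot(z'-z)=0\}$. Connect in parallel two bars that have direction
$\nu$ and lie on different lines. For $g(x)=b+\vartheta x^\perp$, the two
conditions say that $\vartheta=0$ and $\nu\cdot b=0$.

An edge labelled $S_\nu$ is called a \textit{$\nu$-slider}. Two sliders with the
same ends and non-parallel directions form a \textit{weld}. A weld forces its
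ends to have the same motion.

\begin{lemma}\label{lin}
Let $\ell_1,\dots,\ell_r$ be linear forms with rational coefficients in
$t=(t_2,\dots,t_M)\in(\RR^2)^{M-1}$. There is a planar mechanism with
distinguished bodies $B_1,\dots,B_M$ and $r$ springs that has the following
properties. In every configuration with $g_{B_1}=0$, the motions $g_{B_k}=t_k$ are
constant, and the lower and upper bodies of the $j$-th spring have the motions
$0$ and $\ell_j(t)e_2$. Every $t$ occurs.
\end{lemma}

\begin{proof}
We first build a graph of sliders and springs that need not be planar. Let
$g_{B_1}=0$. Join $B_1$ to each $B_k$, $k\ge2$, by an $e_1$-slider and an
$e_2$-slider in series. Then the $t_k$ are constant and arbitrary.

Given two bodies with constant motions $s$ and $s'$, and non-parallel $\nu$ and
$\nu'$, we may attach a new body to them by a $\nu$-slider and a $\nu'$-slider.
Its motion is the unique constant $y$ with $\nu\cdot y=\nu\cdot s$ and
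$\nu'\cdot y=\nu'\cdot s'$. No restriction on the earlier bodies results. The
body $B_1$ supplies $s'=0$, and we have the following operations.
\[
\begin{array}{llll|l}
s&\nu&s'&\nu'&y\\ \hline
(\xi,\zeta)&e_1&0&e_2&(\xi,0)\\
(\xi,\zeta)&e_2&0&e_1&(0,\zeta)\\
(0,\zeta)&(1,q),\ q\in\QQ&0&e_2&(q\zeta,0)\\
(\xi,0)&e_1&(0,\zeta)&e_2&(\xi,\zeta)\\
(\xi,\zeta)&(1,1)&0&e_1&(0,\xi+\zeta)
\end{array}
\]
They extract coordinates, multiply by rational numbers and add. So finitely many
of them produce a new body with motion $\ell_j(t)e_2$. Join $B_1$ to this body by
the $j$-th spring.

Now we remove the crossings. Draw the graph in the plane so that there are
finitely many crossings, each a transversal crossing of two different edges. An
edge may be replaced by a path consisting of that edge and any number of welds,
without changing its effect. We may therefore assume that only welds are crossed,
each at most once. At a crossing of two welds, choose four pairwise non-parallel
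directions for their sliders, and draw the two sliders of each weld side by side.
This leaves four crossings of sliders. Put a new body at each of them, so that
each $\nu$-slider is divided into three $\nu$-sliders.

The new constraints imply the old ones, because $S_\nu$ is a subspace.
Conversely, take a solution of the old constraints with $g_{B_1}=0$. All its
motions are constant. At the crossing of a $\nu$-slider and a $\nu'$-slider,
choose the constant $y$ for which $\nu\cdot y$ and $\nu'\cdot y$ take the values
that they have at the ends of these two sliders. Then the new constraints hold.
The graph is now planar, and Lemma \ref{sub} applies.
\end{proof}

\textbf{6.2. Functionals with finite-dimensional domain.} Let $\mathcal C$ be the
set of Mosco limits of sequences $E_{a_n}$. Its elements are quadratic and lower
semicontinuous \cite{DM}, and they vanish on $\G$. This proves the necessity in
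Theorem \ref{thL}. For non-negative lower semicontinuous quadratic functionals on
a separable Hilbert space, Mosco convergence is equivalent to strong convergence
of the resolvents and is therefore metrizable \cite{AT,MO}. Hence $\mathcal C$ is
closed under Mosco convergence.

Fix a partition $K_1,\dots,K_M$. Let $V$ be the space of maps
\begin{equation}\label{V}
u=g+\sum_{k=2}^Mt_k\mathbf 1_{K_k},\qquad g\in\G,\quad t_k\in\RR^2 .
\end{equation}
This representation is unique.

\begin{lemma}\label{fd}
Let $\ell_1,\dots,\ell_r$ be as in Lemma \ref{lin}. Put
$\Psi(u)=\sum_j\ell_j(t)^2$ for $u\in V$, and $\Psi(u)=+\infty$ otherwise. Then
$\Psi\in\mathcal C$.
\end{lemma}

\begin{proof}
Take the mechanism of Lemma \ref{lin}, and layouts from Lemma \ref{lay} with
$\theta\to0$ and $h\le\theta$. Let $w_Q$ minimize $\int_QW(\nabla w)$ among the
maps equal to $0$ on the lower face of the cell $Q$ and to $e_2$ on its upper
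face. By Korn's inequality the minimum $\gamma$ is attained and is positive. By
scaling, $\gamma$ does not depend on $h$, and $\|w_Q\|_{L^2(Q)}=Ch$.

Put $\kappa_j=1/\gamma$. Let $\Psi_\theta(v)=\gamma^{-1}\sum_j\int_{Q_j}W(\nabla v)$
for admissible $v$, and $\Psi_\theta(v)=+\infty$ otherwise. By parts (I) and
(III) of Theorem \ref{thG}, $\Psi_\theta\in\mathcal C$. It remains to show that
$\Psi_\theta\to\Psi$ in the sense of Mosco.

Let $u$ be given by \eqref{V}. Fix a configuration corresponding to $t$ and add
$g$ to all its motions. Define $v_\theta$ by this configuration in the bodies,
and by $g+\ell_j(t)w_{Q_j}$ in $Q_j$. Then $\Psi_\theta(v_\theta)=\Psi(u)$. The
motions of the bodies do not depend on $\theta$, and $v_\theta=u$ outside a set
of measure at most $\theta$. Hence $v_\theta\to u$ in $L^2$.

Now let $v_\theta\to u$ weakly in $L^2$, with $\Psi_\theta(v_\theta)$ bounded.
Outside a set of measure at most $\theta$, the map $v_\theta$ coincides with some
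$u_\theta\in V$, whose parameters we denote by $g^\theta$ and $t^\theta$. By Lemma
\ref{lin} and the definition of $\gamma$,
$\Psi_\theta(v_\theta)\ge\sum_j\ell_j(t^\theta)^2$. An affine map on $K_k$ is
controlled by its $L^2$ norm on any subset of at least half the measure of $K_k$.
So $u_\theta$ is bounded in the finite-dimensional space $V$. The difference
$v_\theta-u_\theta$ is bounded in $L^2$ and tends to zero in measure, so it tends
to zero weakly. Therefore $u\in V$ and $u_\theta\to u$ in $V$, and we get
$\liminf\Psi_\theta(v_\theta)\ge\Psi(u)$.
\end{proof}

\textbf{6.3. Completion of the proof.} First let $\Phi$ be a continuous
non-negative quadratic form on $L^2$ that vanishes on $\G$. Then
$\Phi(u+g)=\Phi(u)$ for $g\in\G$. So on $V$ the form $\Phi$ depends only on $t$,
and it is a sum of squares of linear forms. Approximate their coefficients by
rational numbers. By Lemma \ref{fd}, the functional equal to $\Phi$ on $V$ and to
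$+\infty$ elsewhere belongs to $\mathcal C$.

Along dyadic partitions the spaces $V$ increase, and their union is dense in
$L^2$. Since $\Phi$ is continuous and convex, these restrictions converge to
$\Phi$ in the sense of Mosco. Hence $\Phi\in\mathcal C$.

Finally, let $\Phi$ be any functional that satisfies the conditions of the
theorem. Its Moreau--Yosida approximations
\[
\Phi_n(u)=\min_v\bigl\{\Phi(v)+n\|u-v\|^2_{L^2}\bigr\}
\]
are continuous quadratic forms that vanish on $\G$, so they belong to
$\mathcal C$. They are weakly lower semicontinuous and increase to $\Phi$.
Therefore they converge to $\Phi$ in the sense of Mosco, and
$\Phi\in\mathcal C$. \qed

\end{document}
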